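\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section} \numberwithin{theorem}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title[Ricci pinching]{The optimal constant in the Ricci pinching problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a complete manifold of dimension $3\le n\le 10$ with
nonnegative Schouten tensor is compact or Ricci-flat. The hypothesis is the
pinching condition $Ric\ge \epsilon Rg$ with $\epsilon=\frac1{2(n-1)}$, and we
show that no smaller constant suffices when $n\ge4$. In dimensions four
through ten this determines all the constants for which the pinching question
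of Hamilton and Ni has a positive answer.
\end{abstract}
\maketitle

\section{Introduction}

Throughout this paper $(M^n,g)$ is a connected Riemannian manifold without
boundary, of dimension $n\ge3$, with Ricci tensor $Ric$ and scalar curvature
$R$. Its {\it Schouten tensor} is
\begin{align}
A=\frac1{n-2}\Big(Ric-\frac{R}{2(n-1)}\,g\Big).
\end{align}
The metric is {\it Ricci pinched}, with constant $\epsilon>0$, if
\begin{align}\label{pinch}
Ric\ge\epsilon Rg\ge0.
\end{align}
This is a scale-invariant substitute for the hypothesis of the Bonnet-Myers
theorem. Hamilton conjectured that a complete three-manifold satisfying
(\ref{pinch}) is compact or flat (see \cite[Conjecture 3.39]{CLN}). Ni asked
whether, in any dimension, a complete manifold satisfying (\ref{pinch}) with
$R>0$ has to be compact (\cite[Remark 3.1]{Ni1}; see also \cite{Ni2}).

Our concern is the way in which the answer depends on $\epsilon$. The critical
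value turns out to be the one at which (\ref{pinch}) becomes a sign condition
on $A$:

\begin{theorem}\label{Main}
Let $(M^n,g)$ be complete, and suppose that
\vskip.05in\noindent $(i)$ $3\le n\le10$, and
\vskip.05in\noindent $(ii)$ $Ric\ge\frac1{2(n-1)}Rg$; equivalently, $A\ge0$.
\vskip.05in\noindent Then $M^n$ is compact or $g$ is Ricci-flat.
\end{theorem}

Nothing is assumed about the sectional curvature or the volume growth. The
constant in $(ii)$ cannot be lowered:

\begin{theorem}\label{Sharp}
Let $n\ge4$ and $0<\epsilon<\frac1{2(n-1)}$. There is a complete, noncompact,
simply connected manifold $(M^n,g)$ with $Ric>\epsilon Rg>0$. Outside a
compact set, $g$ is a constant multiple of $s^{2\mu}(ds^2+g_0)$, where $\mu>0$
and $g_0$ is a flat metric on the $(n-1)$-torus. In particular, its curvature
decays quadratically.
\end{theorem}

\begin{corollary}
Let $4\le n\le10$ and $\epsilon>0$. Every complete $n$-manifold with
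$Ric\ge\epsilon Rg>0$ is compact if and only if $\epsilon\ge\frac1{2(n-1)}$.
\end{corollary}

\begin{remark}
For $n\ge11$ we obtain only the ``only if'' half of the corollary, and we do
not know whether Theorem \ref{Main} remains true. The restriction on the
dimension comes from a single algebraic inequality; see the end of Section
\ref{growth}.
\end{remark}

\subsection{Prior results}
In dimension three every $\epsilon>0$ suffices. After partial results of
Chen-Zhu \cite{CZ} and Lott \cite{Lott}, this was proved by
Deruelle-Schulze-Simon \cite{DSS} for metrics of bounded curvature and by
Lee-Topping \cite{LT} in general. In higher dimensions,
Deruelle-Lee-Schulze-Simon-Topping \cite{DLSST} showed that PIC1 pinched
manifolds are flat or compact. That hypothesis restricts the full curvature
tensor, whereas (\ref{pinch}) says nothing about the Weyl tensor. For K\"ahler
metrics the question is studied by Liu-Ni \cite{LN}, Yin \cite{Yin} and
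Deng-Ji \cite{DJ}.

The result closest to Theorem \ref{Main} is due to Deng and Ji \cite[Remark
3.1]{DJ}: a complete four-manifold satisfying (\ref{pinch}) with
$\epsilon>\frac16$ is compact or Ricci-flat. Their argument is an
$L^2$-estimate for $R$ based on the Bochner formula, in the spirit of the
almost-Schur lemma of De Lellis-Topping \cite{DLT}. Theorem \ref{Main}
includes the endpoint $\epsilon=\frac16$, and it reaches beyond dimension
four, where $\int R^2$ is no longer scale-invariant. Theorem \ref{Sharp} shows
that the number $\frac16$ found by Deng and Ji is optimal.

\subsection{Outline of proof}
Our starting point is the work of Gursky and Viaclovsky \cite{GV} on fully
nonlinear Yamabe problems. They consider conformal metrics $e^{-2u}g$
satisfying (\ref{pinch}), and obtain a weighted gradient estimate by
integrating the divergence of
\begin{align}\label{GVfield}
|\nabla u|^{p-2}e^{\alpha u}\nabla u
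\end{align}
(\cite[Theorem 3.5]{GV}). This estimate and Bishop's volume comparison force a
complete blow-up limit to be flat. We adapt that scheme to a manifold which
comes with no conformal compactification, and hence with no function $u$.

In Section \ref{aux} we produce a substitute. If Theorem \ref{Main} fails,
then for every large $r$ there is a solution of
\begin{align*}
\Delta u+|\nabla u|^2+\Lambda\tr A=r^{-2},
\end{align*}
where the coefficient $\Lambda\ge0$ depends on $u$ and is slowly turned off as
$u$ decreases. The tensor $\Lambda A+\nabla^2u+\tau\,du\otimes du$, for a
suitable constant $\tau$, plays the role of the conformally changed Schouten
tensor.

In Section \ref{int} we combine (\ref{GVfield}), for $p=4$, with the Bochner
and Bianchi identities. The result is an estimate for $\int|\nabla
u|^4e^{\alpha u}$, in which the Ricci term absorbs the errors caused by the
variation of $\Lambda$. The use of free parameters in weighted Bochner
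identities goes back to Gidas-Spruck \cite{GS}. In Section \ref{growth} we
show, using volume comparison, that the estimate is incompatible with every
possible rate of volume growth.

For Theorem \ref{Sharp} we regard (\ref{pinch}), again as in \cite{GV}, as the
condition that $A$ lie in a convex cone. The nonnegative tensors of rank one
are interior to this cone exactly when $\epsilon<\frac1{2(n-1)}$. In Section
\ref{approx} we build an almost Ricci-flat manifold which is collapsed, along
$(n-2)$-tori, to a flat surface with $n-2$ cone points. Each cone point is
filled in with the periodic Schwarzschild metric of Myers \cite{Myers} and
Korotkin-Nicolai \cite{KN}. In Section \ref{conf} a small conformal change,
whose Hessian dominates the error, moves $A$ into the cone. Schwarzschild
surgeries on collapsed metrics were used by Anderson \cite{Anderson}, and the
periodic metrics appear as blow-up limits of Einstein metrics in work of Ozuch
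\cite{Ozuch}.

\subsection{Other curvature conditions}
Below dimension ten the proof tolerates some negative eigenvalues of $A$. Let
$\sigma_k(A)$ be the $k$-th elementary symmetric function of these
eigenvalues.

\begin{theorem}\label{Main2}
Let $N\in\{5,\dots,10\}$ and $\kappa=\frac{10-N}{7N-16}$. Let $(M^n,g)$ be
complete, with $3\le n\le N$, and suppose that
\vskip.05in\noindent $(i)$ $\sigma_1(A)\ge0$ and $\sigma_2(A)\ge0$, and
\vskip.05in\noindent $(ii)$ $A\ge-\kappa\,\sigma_1(A)g$.
\vskip.05in\noindent Then $M^n$ is compact or $g$ is Ricci-flat.
\end{theorem}

Theorem \ref{Main} is the case $N=10$, so we prove Theorem \ref{Main2}
directly. A metric is $k$-admissible if $\sigma_1(A),\dots,\sigma_k(A)>0$. For
$k\ge2$ this implies $A\ge-\frac{n-k}{n(k-1)}\sigma_1(A)g$, by \cite[Theorem
1]{GVW}. Taking $N=\max\{n,5\}$, we conclude that a complete $k$-admissible
manifold with $4\le n\le6$ and $k>n/2$ is compact.

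\section{The auxiliary equation}\label{aux}

In Sections \ref{aux}--\ref{growth}, $(M,g)$ satisfies the hypotheses of
Theorem \ref{Main2}. Put $\sigma=\sigma_1(A)$ and $T=\sigma g-A$. Then
\begin{align}\label{basic}
\dv T=0,\qquad |A|\le\sigma,\qquad 0\le T\le(1+\kappa)\sigma g,\qquad
Ric\ge\tfrac15\sigma g.
\end{align}
The first relation is the contracted Bianchi identity. The second holds
because $\sigma^2-|A|^2=2\sigma_2(A)$. The third follows from the second and
from $(ii)$. For the last, use $Ric=(n-2)A+\sigma g$ and
$(N-2)\kappa\le\frac{15}{19}$.

If $\sigma\equiv0$, then $g$ is Ricci-flat. We therefore assume that {\it $M$
is noncompact and $\sigma\not\equiv0$}, and look for a contradiction. Fix
$o\in M$, and let $B(r)$ be the ball of radius $r$ about $o$.

Choose $0\le\phi_0\in C_c^\infty(M)$ with $\int\sigma(\phi_0^2-1)_+\ge1$, and
set $E_0=\int(|\nabla\phi_0|^2+\phi_0^2)$. Since $\int_0^1dt/t=\infty$, there
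are $t_0\in(0,1)$ and a smooth function $h:[0,\infty)\to[0,1]$ with
\begin{align}\label{hdef}
h=0\ \text{on }[0,t_0],\qquad h=1\ \text{on }[1,\infty),\qquad
0\le th'(t)\le\frac1{80E_0}.
\end{align}
Let $r\ge1$ be so large that $B(r)$ contains the support of $\phi_0$. Let
$\eta:M\to[0,1]$ be smooth, equal to $1$ on $B(r)$, supported in $B(2r)$, and
such that $|\nabla\eta|\le2/r$.

\begin{proposition}\label{exist}
There are a number $\lambda=\lambda(r)\in(0,E_0]$ and a smooth positive
function $\phi\in W^{1,2}(M)$ such that
\begin{align}\label{phieq}
-\Delta\phi+r^{-2}\phi=\Lambda\sigma\phi,\qquad \Lambda=\lambda\eta^2h(\phi),
\end{align}
and $0<\int\Lambda\sigma\phi\le E_0/t_0$. If $\Vol B(r)=O(r^2)$, then
$\lambda(r)\to0$ as $r\to\infty$.
\end{proposition}

\begin{proof}
Let $H(t)=\int_0^{|t|}2sh(s)\,ds$, so that $(t^2-1)_+\le H(t)\le t^2h(|t|)$.
Define
\begin{align*}
E(r)=\inf\Big\{\int\big(|\nabla\phi|^2+r^{-2}\phi^2\big)\ :\
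\phi\in W^{1,2}(M),\ \int\eta^2\sigma H(\phi)=1\Big\}.
\end{align*}
Any $\psi\in W^{1,2}(M)$ with $\psi\ge\phi_0$ has a multiple $c\psi$, with
$0<c\le1$, which satisfies the constraint. In particular $E(r)\le E_0$.

Since $\eta$ has compact support, the constraint is preserved under weak
convergence in $W^{1,2}$. So the infimum is attained at some $\phi\ge0$. This
function solves (\ref{phieq}) with a Lagrange multiplier $\lambda$. It is
smooth and positive, by elliptic regularity and the strong maximum principle.
Multiplying (\ref{phieq}) by $\phi$ gives
\begin{align*}
E(r)=\int\Lambda\sigma\phi^2=\lambda\int\eta^2\sigma h(\phi)\phi^2,
\end{align*}
and the last integral is at least $1$. Thus $0<\lambda\le E(r)$. As
$\Lambda=0$ where $\phi\le t_0$, we also get $0<\int\Lambda\sigma\phi\le
E(r)/t_0$.

If $\Vol B(r)=O(r^2)$, logarithmic cut-off functions provide compactly
supported Lipschitz functions $\psi\ge\phi_0$ with $\int|\nabla\psi|^2$
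arbitrarily small. Each of them gives $\limsup_{r\to\infty}
E(r)\le\int|\nabla\psi|^2$. Hence $\lambda(r)\to0$.
\end{proof}

We now replace $g$ by $r^{-2}g$. The relations (\ref{basic}) are unchanged,
$\eta$ is supported in $B(2)$, and $|\nabla\eta|\le2$. {\it Until the end of
Section \ref{growth}, integrals are taken in the rescaled metric, with the
volume measure normalized so that $B(1)$ has measure one.} Constants $C$ are
independent of $r$. With
\begin{align*}
u=\log\phi,\qquad S=|\nabla u|^2,
\end{align*}
equation (\ref{phieq}) takes the two equivalent forms
\begin{align}\label{ueq}
-\Delta\phi+\phi=\Lambda\sigma\phi,\qquad \Delta u+S+\Lambda\sigma=1.
\end{align}
Let $V(r)$ be the volume of the ball of radius $r$ in the original metric.
Proposition \ref{exist} says that
\begin{align}\label{flux}
0<\mathcal F:=\int\Lambda\sigma\phi\le\frac{E_0}{t_0}\,\frac{r^2}{V(r)}.
\end{align}

\section{Integral estimates}\label{int}

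Besides the Bishop-Gromov theorem, we use three standard consequences of
$Ric\ge0$ on a complete manifold. Their constants depend only on the
dimension.
\vskip.05in\noindent $(a)$ The heat kernel satisfies $p_t(x,y)\le
C\Vol(B(y,\sqrt t))^{-1}e^{-d(x,y)^2/5t}$ (\cite{LY}).
\vskip.05in\noindent $(b)$ A positive harmonic function $f$ on $B(x,1)$
satisfies $|\nabla\log f|(x)\le C$ (\cite{CY}).
\vskip.05in\noindent $(c)$ If $f$ has mean zero on a ball $B$ of radius
$\rho$, then $\int_Bf^2\le C\rho^2\int_B|\nabla f|^2$ (\cite{Buser}).

\subsection{Linear estimates}

\begin{lemma}\label{Lq}
For $0<q<\frac N{N-2}$ we have $\int\phi^q\le C(n,q)\mathcal F^q$.
\end{lemma}

\begin{proof}
Since $\phi\in W^{1,2}$, we have $\phi=\int_0^\infty
e^{-t}e^{t\Delta}(\Lambda\sigma\phi)\,dt$, and the source $\Lambda\sigma\phi$
is supported in $B(2)$. Let $y\in B(2)$, and let $p_t$ now denote the heat
kernel relative to the normalized measure. By $(a)$ and the Bishop-Gromov
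theorem, $p_t(\cdot,y)\le C(1+t^{-n/2})$. Also $\int p_t(\cdot,y)\le1$. For
$q\ge1$ it follows that
\begin{align*}
\|p_t(\cdot,y)\|_{L^q}\le C\big(1+t^{-\frac n2(1-\frac1q)}\big).
\end{align*}
This is integrable against $e^{-t}dt$, because $q<\frac n{n-2}$. Minkowski's
inequality proves the lemma for $q\ge1$.

Next, $\frac d2\le\frac{d^2}{6t}+\frac{3t}8$. So $(a)$ and the Bishop-Gromov
theorem give $\int p_t(\cdot,y)e^{d(\cdot,y)/2}\le Ce^{3t/8}$, and therefore
$\int\phi\,e^{d(\cdot,o)/2}\le C\mathcal F$. The case $q<1$ follows from
H\"older's inequality, since $\int e^{-c\,d(\cdot,o)}\le C(n,c)$ for every
$c>0$.
\end{proof}

\begin{lemma}\label{finite}
Let $0<\alpha<1$ or $\alpha=2$. Then $S$ is bounded, and
$(1+|\nabla^2u|^2)e^{\alpha u}$ is integrable.
\end{lemma}

\begin{proof}
The function $e^{\alpha u}=\phi^\alpha$ is integrable, by Lemma \ref{Lq} or
because $\phi\in L^2$. Outside $B(2)$ we have $\Delta\phi=\phi$, so
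$\phi(x)\cos t$ is harmonic on the corresponding part of $M\times\mathbf R$.
By $(b)$, $S$ is bounded outside $B(3)$, and hence on $M$.

Outside $B(2)$, the Bochner formula gives $\frac12\Delta
S\ge|\nabla^2u|^2-\langle\nabla u,\nabla S\rangle$. Multiply by
$\chi^2e^{\alpha u}$, where $\chi$ is a cut-off function supported there, and
use $|\nabla S|\le2\sqrt S\,|\nabla^2u|$. We obtain
\begin{align*}
\int\chi^2|\nabla^2u|^2e^{\alpha u}\le
C\int\big(\chi^2S^2+|\nabla\chi|^2S\big)e^{\alpha u}.
\end{align*}
The right side stays bounded as $\chi$ increases to $1$ outside $B(3)$ with
$|\nabla\chi|\le2$.
\end{proof}

On a complete manifold, $\int\dv X=0$ for every integrable $C^1$ vector field
$X$ whose divergence is the sum of an integrable function and a nonnegative
one. This follows by using cut-off functions and monotone convergence. By
Lemma \ref{finite}, it applies to every vector field used below. For instance,
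$X=e^{\alpha u}\nabla u$ gives
\begin{align}\label{first}
\int\Lambda\sigma\,e^{\alpha u}=\int\big(1+(\alpha-1)S\big)e^{\alpha u}.
\end{align}

\subsection{The gradient estimate}
For real numbers $\alpha$ and $\tau$, define
\begin{align*}
Z&=\Lambda A+\nabla^2u+\tau\,du\otimes du,\\
K&=\tfrac12(\alpha-2\tau)(3-\alpha)-\tfrac{n-1}n(1-\tau)^2,\\
J&=2(1+\kappa)(\alpha-\tau)-\tfrac32(\alpha-2\tau).
\end{align*}

\begin{theorem}\label{grad}
Let $0<\alpha<1$ or $\alpha=2$, and let $\tau\le\alpha$. If $K>0$ and $\lambda
J\le\frac1{20}$, then
\begin{align}\label{gradest}
\int\big(|Z|^2+\sigma|\nabla u|^2+|\nabla u|^4\big)e^{\alpha u}
\le C\int e^{\alpha u},
\end{align}
where $C=C(n,\alpha,\tau,E_0)$.
\end{theorem}

\begin{proof}
For a symmetric two-tensor $P$, let $Q(P)=|P|^2-(\tr P)^2$. Put $Y=S\Delta
u-\nabla^2u(\nabla u,\nabla u)$. Since $Q(du\otimes du)=0$,
\begin{align}\label{expand}
Q(Z)=Q(\nabla^2u)+\Lambda^2Q(A)-2\tau Y-2\Lambda\langle T,\nabla^2u\rangle
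-2\tau\Lambda T(\nabla u,\nabla u).
\end{align}
Write $f_1\simeq f_2$ when $\int(f_1-f_2)e^{\alpha u}=0$. We take the
divergences of the three vector fields
\begin{align*}
e^{\alpha u}\big(\tfrac12\nabla S-\Delta u\,\nabla u\big),\qquad
e^{\alpha u}\Lambda\,T(\nabla u),\qquad e^{\alpha u}S\,\nabla u.
\end{align*}
Using the Bochner formula for the first, $\dv T=0$ for the second, and
(\ref{ueq}) for the third, we find
\begin{align*}
Q(\nabla^2u)&\simeq\alpha Y-Ric(\nabla u,\nabla u),\\
-\Lambda\langle T,\nabla^2u\rangle&\simeq
\alpha\Lambda T(\nabla u,\nabla u)+T(\nabla\Lambda,\nabla u),\\
2Y&\simeq3S\Delta u+\alpha S^2=3S(1-\Lambda\sigma)-(3-\alpha)S^2.
\end{align*}
On the other hand, (\ref{ueq}) gives $\tr Z=1-(1-\tau)S$. If $Z_0$ is the
trace-free part of $Z$, then
\begin{align*}
Q(Z)=|Z_0|^2-\tfrac{n-1}n\big(1-(1-\tau)S\big)^2.
\end{align*}
Substituting these relations into (\ref{expand}) yields the identity
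\begin{align}\label{identity}
\begin{split}
|Z_0|^2&+KS^2+Ric(\nabla u,\nabla u)+\Lambda^2(\sigma^2-|A|^2)\\
&\simeq\Lambda\Big(2(\alpha-\tau)T(\nabla u,\nabla u)
-\tfrac32(\alpha-2\tau)\sigma S\Big)+2T(\nabla\Lambda,\nabla u)\\
&\quad+\tfrac{n-1}n
+\Big(\tfrac32(\alpha-2\tau)-\tfrac{2(n-1)}n(1-\tau)\Big)S.
\end{split}
\end{align}

By (\ref{basic}), the left side is at least $|Z_0|^2+KS^2+\frac15\sigma S$.
The first term on the right is at most $\Lambda J\sigma S$, and hence at most
$\frac1{20}\sigma S$, because $0\le\Lambda\le\lambda$. For the second term we
use
\begin{align*}
\nabla\Lambda=\lambda\eta^2\phi h'(\phi)\nabla u+2\lambda h(\phi)\eta\nabla\eta,
\end{align*}
together with $0\le T\le2\sigma g$, $\lambda\le E_0$ and (\ref{hdef}). This
gives
\begin{align*}
2T(\nabla\Lambda,\nabla u)\le\tfrac1{20}\sigma S
+16\lambda h(\phi)\eta\,\sigma\sqrt S
\le\tfrac1{10}\sigma S+1280E_0\Lambda\sigma.
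\end{align*}
The integral of the last term is controlled by (\ref{first}). Altogether,
\begin{align*}
\int\big(|Z_0|^2+KS^2+\tfrac1{20}\sigma S\big)e^{\alpha u}
\le C\int(1+S)e^{\alpha u}.
\end{align*}
Since $CS\le\frac K2S^2+C'$ and $|Z|^2\le|Z_0|^2+C(1+S^2)$, inequality
(\ref{gradest}) follows.
\end{proof}

\section{Volume growth and completion of proof}\label{growth}

The proof of Theorem \ref{Main2} now divides into two cases, according to
whether $V(r)/r^2$ is bounded as $r\to\infty$. Each uses Theorem \ref{grad},
with a different weight.

\subsection{Superquadratic growth}

\begin{proposition}\label{large}
There is a constant $c>0$, independent of $r$, such that $\mathcal F\ge c$.
Consequently $V(r)=O(r^2)$.
\end{proposition}

\begin{proof}
Let $D=5N-8$, and for small $\delta>0$ take
\begin{align*}
\alpha=\frac{6(N-4)}D\in(0,1),\qquad \tau=-\frac{N+8}D+\delta.
\end{align*}
For $N=10$ these are $\alpha=\frac67$ and $\tau=-\frac37+\delta$. When
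$\delta=0$ we have
\begin{align*}
\alpha-2\tau=\tfrac{8(N-1)}D,\quad 3-\alpha=\tfrac{9N}D,\quad
1-\tau=\tfrac{6N}D,\quad (1+\kappa)(\alpha-\tau)=\tfrac{6(N-1)}D.
\end{align*}
Since $\frac{n-1}n\le\frac{N-1}N$, it follows that
\begin{align*}
K\ge\frac{3(N-4)}D\,\delta-\delta^2,\qquad J=(1-2\kappa)\delta\le\delta.
\end{align*}
Fix $\delta$ so small that $K>0$ and $E_0\delta\le\frac1{20}$. Theorem
\ref{grad} and Lemma \ref{Lq} then give
\begin{align}\label{S2}
\int S^2\phi^\alpha\le C\mathcal F^\alpha.
\end{align}
Choose $q$ with
\begin{align*}
1<2-\alpha=\frac{4N+8}{5N-8}<q<\frac N{N-2}.
\end{align*}
This is possible because $N(5N-8)-(4N+8)(N-2)=(N-4)^2>0$.

Let $\chi$ be the continuous function which is $0$ on $[0,t_0/2]$, $1$ on
$[t_0,\infty)$, and linear in between. Multiply the first equation in
(\ref{ueq}) by $\chi(\phi)$ and integrate. As $\chi(\phi)=1$ wherever
$\Lambda\ne0$,
\begin{align*}
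\mathcal F=\int\phi\chi(\phi)+\frac2{t_0}\int_{\{t_0/2<\phi<t_0\}}\phi^2S
\le C\int\phi^q+C\int S\,\phi^{(\alpha+q)/2}.
\end{align*}
By the Cauchy-Schwarz inequality, (\ref{S2}) and Lemma \ref{Lq},
\begin{align*}
\mathcal F\le C\big(\mathcal F^q+\mathcal F^{(\alpha+q)/2}\big).
\end{align*}
Both exponents exceed $1$ and $\mathcal F>0$, so $\mathcal F\ge c$. The last
assertion follows from (\ref{flux}).
\end{proof}

\subsection{At most quadratic growth}

\begin{lemma}\label{poincare}
We have $\int\phi^2\le C(n)\int|\nabla\phi|^2$.
\end{lemma}

\begin{proof}
Let $\chi$ vanish on $B(2)$ and equal $1$ outside $B(3)$, with $0\le\chi\le1$
and $|\nabla\chi|\le1$. Multiplying (\ref{ueq}) by $\chi^2\phi$ gives
$\int\chi^2\phi^2\le2\int\chi\phi|\nabla\phi|$. Hence
\begin{align}\label{outside}
\int_{M\setminus B(3)}\phi^2\le4\int|\nabla\phi|^2.
\end{align}
Since $M$ is noncompact, there is a point $y$ with $d(o,y)=4$. The ball
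$B(y,1)$ lies in $B(5)\setminus B(3)$, and by the Bishop-Gromov theorem it
carries at least the fraction $9^{-n}$ of the volume of $B(5)$. If $\bar\phi$
is the mean of $\phi$ on $B(5)$, then $(c)$ and (\ref{outside}) give
\begin{align*}
\int_{B(5)}\bar\phi^2\le
2\cdot9^n\int_{B(y,1)}\big((\phi-\bar\phi)^2+\phi^2\big)
\le C\int|\nabla\phi|^2.
\end{align*}
A second application of $(c)$ bounds $\int_{B(5)}\phi^2$ in the same way.
\end{proof}

\begin{proposition}\label{small}
There is a constant $c>0$, independent of $r$, such that $\lambda\ge c$.
\end{proposition}

\begin{proof}
We may assume $\lambda\le\frac1{60}$. Take $\alpha=2$ and $\tau=\frac12$, so
that $K>\frac14$ and $J\le3$. Let $dm$ be the probability measure whose
density is proportional to $e^{2u}$. By Theorem \ref{grad} and (\ref{first}),
\begin{align}\label{mbounds}
\int\big(|Z|^2+\sigma S+S^2+\Lambda\sigma\big)\,dm\le C.
\end{align}

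We use (\ref{GVfield}) once more, this time with $p$ close to $2$. For
$0<\theta\le1$ the vector field $S^\theta e^{2u}\nabla u$ is $C^1$. Its
divergence is zero where $S=0$. Elsewhere, with $\xi=\nabla u/|\nabla u|$, it
equals
\begin{align*}
S^\theta e^{2u}\big(1+S-\Lambda\sigma+2\theta\,\nabla^2u(\xi,\xi)\big).
\end{align*}
By the definition of $Z$, we have $-\nabla^2u(\xi,\xi)\le|Z|+\frac12S
+\Lambda\sigma$. Therefore
\begin{align*}
\int S^\theta(1+S)\,dm\le3\int S^\theta\Lambda\sigma\,dm
+\theta\int(1+S)(S+2|Z|)\,dm.
\end{align*}
The last integral is bounded, by (\ref{mbounds}). By H\"older's inequality,
\begin{align*}
\int S^\theta\Lambda\sigma\,dm\le\Big(\lambda\int\sigma S\,dm\Big)^\theta
\Big(\int\Lambda\sigma\,dm\Big)^{1-\theta}\le C\lambda^\theta.
\end{align*}
Finally $S\le S^\theta(1+S)$, while Lemma \ref{poincare} says that $\int
S\,dm\ge1/C(n)$. Thus $1\le C(\lambda^\theta+\theta)$, with $C\ge1$
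independent of $\theta$ and $r$. The choice $\theta=1/(2C)$ gives a lower
bound for $\lambda$.
\end{proof}

By Propositions \ref{large} and \ref{exist}, $\lambda(r)\to0$ as $r\to\infty$.
This contradicts Proposition \ref{small}, and Theorems \ref{Main2} and
\ref{Main} are proved.

\begin{remark}
Let $\kappa=0$. Since $E_0$ may be arbitrarily large, Proposition \ref{large}
needs parameters arbitrarily close to the region $J\le0$, that is,
$\tau\le-\alpha/2$. On the line $\tau=-\alpha/2$, the condition $K\ge0$ reads
\begin{align*}
\frac{n-1}n\le\frac{\alpha(3-\alpha)}{(1+\alpha/2)^2}.
\end{align*}
The maximum of the right side is $\frac9{10}$, attained at $\alpha=\frac67$.
\end{remark}

\section{An almost Ricci-flat manifold}\label{approx}

The rest of the paper is devoted to Theorem \ref{Sharp}. Its notation is
independent of Sections \ref{aux}--\ref{growth}.

\subsection{The building block}
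The following is the Riemannian form of the solution found in \cite{Myers} and
\cite{KN}. We need its dependence on the parameter, so a proof is included in
the Appendix.

\begin{proposition}\label{block}
For each small $a>0$ there is a Ricci-flat four-manifold $(X_a,h_a)$ with the
following properties.
\vskip.05in\noindent $(i)$ Outside a closed union of surfaces, $X_a$ is
parametrized by $r>0$, $z\in\mathbf R$, $\theta\in\mathbf R/2\pi\mathbf Z$ and
$\tau\in\mathbf R/P_a\mathbf Z$, and
\begin{align}\label{weyl}
h_a=e^{2U}d\tau^2+e^{2k-2U}(dr^2+dz^2)+r^2e^{-2U}d\theta^2,
\end{align}
where $U$ and $k$ are functions of $(r,z)$. The $\theta$-circles and the
$\tau$-circles are contractible in every sublevel set $\{r\le r_1\}$.
\vskip.05in\noindent $(ii)$ The map $z\mapsto z+1$ generates a free, proper,
isometric action of $\mathbf Z$, and $r$ is a proper function on the quotient.
\vskip.05in\noindent $(iii)$ For $r\ge1$, the functions $U-a\log r$ and
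$k-a^2\log r-k_a$ and their derivatives up to order two are $O(e^{-r})$,
uniformly in $a$.
\vskip.05in\noindent $(iv)$ The constants $k_a$ and $P_a$ are continuous in
$a$, with $k_a=O(a^2)$ and $P_a=4\pi ae^{O(a)}$.
\end{proposition}

\subsection{The base surface}
Let $m=n-2\ge2$ and $\beta=1-\frac1m$. For $j\in\mathbf Z/m\mathbf Z$ let
$p_j=p_0e^{2\pi ij/m}\in\mathbf C$, where $p_0>0$ is chosen so that
$|p_j-p_{j+1}|=1$. On $\Sigma=\mathbf C\setminus\{p_0,\dots,p_{m-1}\}$ put
\begin{align*}
G_j=\log|w-p_j|,\qquad G=\sum_jG_j=\log|w^m-p_0^m|,\qquad
g_\Sigma=e^{-2G/m}|dw|^2.
\end{align*}
The metric $g_\Sigma$ is flat. It has cone angle $2\pi\beta$ at each $p_j$,
and a cylindrical end at infinity.

All estimates are made in a {\it standard coordinate} $\zeta$. This is
$\zeta=t+i\theta=\log(w-p_j)$ near $p_j$, it is $\zeta=s+i\theta=\log w$ near
infinity, and it is $\zeta=w$ on the remaining compact part of $\Sigma$. A
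condition such as $t\ge-\ell$ or $s\le\ell$ restricts only the points where
$t$ or $s$ is defined. Writing $g_\Sigma=e^{2\nu_0}|d\zeta|^2$, we have, with
derivatives,
\begin{align}\label{nu0}
\nu_0=\beta t+\text{const}+O(e^t)\ \text{ near }p_j,\qquad
\nu_0=O(e^{-s})\ \text{ near }\infty.
\end{align}
We fix a positive continuous weight $\omega$ on $\Sigma$, with
$\omega=e^{\beta t}$ near each $p_j$ and $\omega=s^{-2}$ near infinity.

On the product of a domain in $\Sigma$ with an $m$-torus, consider metrics
\begin{align}\label{ansatz}
g=e^{2\nu}|d\zeta|^2+\sum_je^{2v_j}d\theta_j^2,
\end{align}
where $\nu$ and the $v_j$ depend only on $\zeta$. We identify a symmetric
two-tensor with its matrix in the frame obtained by rescaling the coordinate
vector fields to the common length $e^\nu$. Let $v=\sum_jv_j$. By the formulas
for a multiply warped product, $Ric$ consists of a $2\times2$ block $Ric'$ and
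$m$ further diagonal entries $Ric_j$, given by
\begin{align}\label{ric}
\begin{split}
-Ric_j&=\Delta v_j+\langle dv,dv_j\rangle,\\
-\tr Ric'&=2\Delta\nu+\Delta v+\textstyle\sum_j|dv_j|^2,\\
-Ric'(\partial_\zeta,\partial_\zeta)&=v_{\zeta\zeta}-2\nu_\zeta v_\zeta
+\textstyle\sum_j(v_j)_\zeta^2.
\end{split}
\end{align}
The operations on the right are Euclidean. For a function $\psi$ on $\Sigma$,
let $D^2\psi$ be its $g_\Sigma$-Hessian in the standard coordinate, bordered
by zeros to form an $n\times n$ matrix. Its Hessian with respect to $g$ is
\begin{align}\label{hess}
\nabla^2\psi=D^2\psi+O\Big(|d\psi|\big(|d(\nu-\nu_0)|
+\textstyle\sum_j|dv_j|\big)\Big).
\end{align}

\subsection{The approximate solution}
For small $a>0$ set
\begin{align*}
b=\frac{m-1}{m-ma-a^2},\quad \mu=a^2b,\quad
L(t)=\frac{\log(1+\mu t)}{a^2},\quad \ell=3m\log\frac1a.
\end{align*}
Then $b=\beta+O(a)$ and $(1-a)b=\beta+\mu/m$. Moreover $L''=-a^2(L')^2$, and
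$L(t)=bt-\frac12a^2b^2t^2+O(a^4|t|^3)$ for $|\mu t|\le\frac12$. From now on,
constants are independent of $a$. On the region
\begin{align*}
\Sigma_a=\{t\ge-\ell-3,\ s\le\ell+1\}
\end{align*}
we define, in the coordinate $w$,
\begin{align}\label{defv}
\begin{split}
v_j&=aL(G_j)+(a^2-a)L(G_{j+1}),\\
\nu&=\sum_j\Big((1-a)L(G_j)-G_j+\tfrac12a^2b^2G_jG_{j+1}\Big).
\end{split}
\end{align}
Passing to the standard coordinate adds $t$ to $\nu$ near $p_j$, and adds $s$
near infinity.

Since $G_{j\pm1}(p_j)=0$, near $p_j$ these functions differ by $O(e^t)$, in
$C^2$, from
\begin{align}\label{model}
\bar\nu=(1-a)L(t)+c_a,\qquad \bar v_j=aL(t),\qquad \bar v_{j-1}=(a^2-a)L(t),
\end{align}
and $\bar v_i=v_i(p_j)$ for $i\ne j,j-1$. By symmetry, the constant $c_a$ is
the same for all $j$. Using $L''=-a^2(L')^2$, one checks from (\ref{ric}) that
the corresponding metric $\bar g$ is Ricci-flat. It is the product of a Kasner
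metric and a flat one.

\begin{lemma}\label{error}
On $\Sigma_a$ the metric defined by (\ref{defv}) satisfies
\begin{align*}
|d(\nu-\nu_0)|+\sum_j|dv_j|\le Ca,\qquad |Ric|\le Ca^3\ell^4\omega.
\end{align*}
\end{lemma}

\begin{proof}
The first and second derivatives of the $G_j$ are bounded in the standard
coordinates. On $\Sigma_a$ we have $|G_j|\le C\ell$ and
$(1-a)L'(G_j)=\beta+O(a^2\ell)$. This proves the first inequality.

Now fix a point of $\Sigma$, and let $\Phi_j=G_j-G_{j+1}$. As $a\to0$, with
derivatives,
\begin{align*}
v_j&=a\beta\Phi_j+a^2(\text{a harmonic function})+O(a^3),\qquad
v=a^2\beta G+O(a^3),\\
\nu&=\nu_0+a^2\Big(\frac\beta mG-\frac{\beta^2}4\sum_j\Phi_j^2\Big)+O(a^3).
\end{align*}
Since $\Delta\Phi_j^2=2|d\Phi_j|^2$, the first two lines of (\ref{ric}) are
$O(a^3)$. In the coordinate $w$, the third is $\frac14a^2\beta\,\Omega+O(a^3)$,
where $y_j=(w-p_j)^{-1}$ and
\begin{align*}
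\Omega=-2\sum_jy_j^2+\frac2m\Big(\sum_jy_j\Big)^2
+\beta\sum_j(y_j-y_{j+1})^2.
\end{align*}
The poles of $\Omega$ are at most simple, because $-2+\frac2m+2\beta=0$. By
symmetry, $w^2\Omega$ is a rational function of $w^m$. As such it has at most
one pole, and it vanishes both at $0$ and at $\infty$. Therefore
$\Omega\equiv0$, and at each point $Ric=O(a^3)$.

It remains to make this uniform. Let $\Theta=1+\max_j|G_j|$ at the given
point. For a fixed small $c>0$, the entries of $Ric$ are holomorphic functions
of $a$ on the complex disc $|a|\le c\Theta^{-1/2}$. On this disc the first and
second derivatives of $\nu$ and $v_j$ are bounded, so the entries are bounded
by $C$. Near $p_j$ they are bounded by $Ce^t$. Indeed, the comparison with
(\ref{model}) and the vanishing of (\ref{ric}) for (\ref{model}) both hold on
the whole disc. The Schwarz lemma now gives
\begin{align*}
|Ric|\le Ca^3\Theta^{3/2}\ \text{ on }\Sigma_a,\qquad
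|Ric|\le Ca^3\Theta^{3/2}e^t\ \text{ near }p_j.
\end{align*}
Since $\Theta\le C\ell$ on $\Sigma_a$, and $s^{-2}\ge(\ell+1)^{-2}$ there, the
lemma follows.
\end{proof}

\subsection{Gluing}

\begin{proposition}\label{glue}
For a sequence of values $a\to0$ there is a simply connected Riemannian
manifold $(M^n,g)$, obtained from $\{t\ge-\ell-3\}\times T^m$ by attaching $m$
compact pieces, such that:
\vskip.05in\noindent $(i)$ $g$ is Ricci-flat on the compact pieces and where
$t\le-\ell-2$;
\vskip.05in\noindent $(ii)$ $g=e^{2\mu s}(ds^2+g_0)$ where $s\ge\ell+1$, with
$g_0=d\theta^2+\sum_jd\theta_j^2$;
\vskip.05in\noindent $(iii)$ over $\Sigma_a$ we have $|Ric|\le
Ca^3\ell^5\omega$, and $\nabla^2\psi=D^2\psi+O(a|d\psi|)$ for every function
$\psi$ on $\Sigma$.
\end{proposition}

\begin{proof}
We modify (\ref{defv}) in three steps, using cut-off functions of $s$ or $t$
whose derivatives are bounded.

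{\it Step 1.} On $\ell\le s\le\ell+1$ we have $G_j=s+O(a^6)$ in $C^2$. From
the expansion of $L$ and the relation $m(1-a)b-(m-1)=\mu$, both $\nu$ and
$v_j$ equal $\mu s+O(a^3\ell^3)$ in $C^2$. We cut off these errors, and set
$\nu=v_j=\mu s$ for $s\ge\ell+1$. By (\ref{ric}), on the transition region
$Ric=O(a^3\ell^3)=O(a^3\ell^5\omega)$.

{\it Step 2.} On $-\ell-1\le t\le-\ell$ we cut off the difference between
(\ref{defv}) and (\ref{model}), so that $g=\bar g$ for $t\le-\ell-1$. On this
transition region $Ric=O(e^t)$, and $e^t=e^{t/m}\omega\le a^3\omega$. The
first inequality of Lemma \ref{error} survives Steps 1 and 2, so (\ref{hess})
gives the Hessian estimate in $(iii)$.

{\it Step 3.} Let $\bar h$ be the metric (\ref{weyl}) with $U=a\log r$ and
$k=a^2\log r+k_a$. Define $r_0$ and $\rho$ by
\begin{align*}
r_0^{a^2}=e^{-k_a}/b,\qquad \rho=e^{c_a}r_0^{a-1}.
\end{align*}
Since $b\to\beta<1$, we have $\log r_0\ge ca^{-2}$ for some $c>0$. Near $p_j$,
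substitute
\begin{align}\label{subst}
r=r_0e^{L(t)},\qquad \theta_j=\rho r_0^a\tau,\qquad
\theta_{j-1}=\rho b^{-1}r_0^{-a}z.
\end{align}
Then $e^{k_a}r^{a^2-1}dr=dt$, and it follows that
\begin{align}\label{match}
\bar g=\rho^2\bar h+\sum_{i\ne j,j-1}e^{2\bar v_i}d\theta_i^2.
\end{align}
Give all the variables $\theta_i$ the period $\rho r_0^aP_a$. Under
(\ref{subst}), $\tau$ then has period $P_a$, and $z$ has period
\begin{align*}
N_a=bP_ar_0^{2a}.
\end{align*}
By Proposition \ref{block}$(iv)$, $N_a$ is continuous in $a$ and tends to
infinity as $a\to0$. So it is an integer for a sequence of values $a\to0$. For
these values we use (\ref{subst}) to attach, at each $p_j$, a compact sublevel
set of $r$ in $(X_a/N_a\mathbf Z)\times T^{m-2}$. We give it the metric
(\ref{match}) with $h_a$ in place of $\bar h$.

On $-\ell-3\le t\le-\ell-1$ we have $\log r\ge ca^{-2}-C\ell$. The frame
vectors in the $t$ and $\theta_{j-1}$ directions are $rL'\partial_r$ and
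$rL'\partial_z$. By Proposition \ref{block}$(iii)$, the two metrics therefore
have relative difference $O(r^2e^{-r})$ in $C^2$, measured in our frame. This
is smaller than any power of $a$, whereas $\omega\ge ca^{3m}$ on this region.
Interpolating between the two metrics on $-\ell-2\le t\le-\ell-1$ thus
achieves $(i)$ and preserves $(iii)$. Both metrics are diagonal, so our
convention for matrices still applies.

Finally, outside a set of codimension two, $M$ is diffeomorphic to
$\Sigma\times T^m$. Hence $\pi_1(M)$ is generated by loops around the $p_j$
and by the $\theta_j$-circles. These are the $\theta$-circles and
$\tau$-circles of the $j$-th piece, so they are contractible.
\end{proof}

\section{The conformal deformation}\label{conf}

Fix $0<\epsilon<\frac1{2(n-1)}$, and let
$\kappa=\frac{1-2(n-1)\epsilon}{n-2}>0$. Let $\mathcal C$ be the open convex
cone of symmetric two-tensors $P$ with
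\begin{align*}
P+\kappa(\tr_gP)g>0.
\end{align*}
It depends only on the conformal class of $g$, and it contains every nonzero
$P\ge0$. The condition $A\in\mathcal C$ is equivalent to $Ric>\epsilon Rg>0$.
The Schouten tensor of $e^{-2u}g$ is
\begin{align}\label{change}
A_u=A+\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g.
\end{align}
We will twice use the following observation, which underlies the deformations
of Aubin \cite{Aubin} and Ehrlich \cite{Ehrlich}. Yuan \cite{Yuan} combined it
with Morse functions to produce admissible metrics.

\begin{lemma}\label{convexify}
Let $f$ be a smooth function whose Hessian lies in $\mathcal C$ at each of its
critical points in a compact set $\mathcal K$. Then $\nabla^2f+q\,df\otimes
df\in\mathcal C$ on $\mathcal K$ for all large constants $q$.
\end{lemma}

\begin{proof}
At each point some $q$ works, since either $df\otimes df$ or $\nabla^2f$ lies
in $\mathcal C$. The same $q$ works in a neighborhood, and so does every
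larger one. Now cover $\mathcal K$ by finitely many such neighborhoods.
\end{proof}

\subsection{An almost convex function on the base}

\begin{lemma}\label{psi}
There is a smooth function $\psi$ on $\Sigma$ with the following properties.
Near each $p_j$ it is a positive multiple of $e^{\beta t}$. Near infinity it
is $s-\log s+\text{\rm const}$. For some $c>0$ it satisfies
\begin{align}\label{psiineq}
D^2\psi+\kappa(\tr D^2\psi)I\ge c\,\omega I\quad\text{on }\Sigma.
\end{align}
\end{lemma}

\begin{proof}
The only critical point of the harmonic function $G$ is $w=0$. By cutting off
lower order terms, we change $G$ into $t+\text{const}$ near each $p_j$ and
into $ms$ near infinity, without creating critical points. Near $0$ we add a
small generic multiple of $\operatorname{Re}w$, with a cut-off. The critical
points then lie where the function is harmonic, and they are nondegenerate
saddles.

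Next we compose with a diffeomorphism which is supported near the saddles and
fixes them. Its differential at each saddle can be any linear map of positive
determinant. So we can arrange that the Hessian there has eigenvalues $1$ and
$-\kappa/(2+2\kappa)$. The result is a proper function $f:\Sigma\to\mathbf R$
with $D^2f\in\mathcal C$ at all its critical points.

Let $F_\infty(x)=x/m-\log x$. By (\ref{nu0}),
\begin{align}\label{ends}
\begin{split}
D^2f+\beta\,df\otimes df&=\beta\,d\theta^2+O(e^t)\quad\text{near }p_j,\\
D^2\big(F_\infty(f)\big)&=s^{-2}ds^2+O(e^{-s})\quad\text{near }\infty.
\end{split}
\end{align}
For a large $x_0$, these tensors lie in $\mathcal C$ where $f\le-x_0$ and
where $f\ge x_0$, respectively. Choose a smooth function $q$ on $\mathbf R$ as
follows. On $[-x_0,x_0]$ it is as large as Lemma \ref{convexify} requires for
$\mathcal K=\{|f|\le x_0\}$. On $(-\infty,-x_0]$ it is at least $\beta$, with
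equality near $-\infty$. On $[x_0,\infty)$ it is at least
$F_\infty''/F_\infty'$, with equality near $+\infty$.

Solve $F''=qF'$ with $F'>0$, normalized so that $F'=F_\infty'$ near $+\infty$
and $F(-\infty)=0$. Then $\psi=F(f)$ has the required form on the ends, and
\begin{align*}
D^2\psi=F'(f)\big(D^2f+q(f)\,df\otimes df\big)\in\mathcal C.
\end{align*}
This gives (\ref{psiineq}) on compact sets, and (\ref{ends}) gives it on the
ends.
\end{proof}

\subsection{Proof of Theorem \ref{Sharp}}
Let $(M,g)$ be given by Proposition \ref{glue}, with $a$ small. The function
$\psi$ does not depend on $a$. Set $u=\mu\psi$ where $t\ge-\ell-2$. Near $p_j$
continue it as $u=\mu\chi(\psi)$, where $\chi$ is smooth and convex with
$0\le\chi'\le1$. We choose $\chi$ so that $\chi(\psi)=\psi$ for
$t\ge-\ell-2$, and $\chi(\psi)$ is constant for $t\le-\ell-3$. Extend $u$ by
constants to the compact pieces. We examine $A_u$ region by region.

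Over $\Sigma_a$ we have $|d\psi|+|d\psi|^2\le C\ell^2\omega$, and $\mu$ is
comparable to $a^2$. So where $t\ge-\ell-2$ and $s\le\ell+1$, formula
(\ref{change}) and Proposition \ref{glue}$(iii)$ give
\begin{align*}
A_u=\mu\big(D^2\psi+O(a\ell^5\omega)\big).
\end{align*}
Since $a\ell^5\to0$, this lies in $\mathcal C$ by (\ref{psiineq}).

Where $-\ell-3\le t\le-\ell-2$ the metric $g$ is Ricci-flat, and hence
\begin{align*}
A_u=\mu\chi'\big(D^2\psi+O(a\omega)\big)+\mu\chi''\,d\psi\otimes d\psi
\in\overline{\mathcal C}.
\end{align*}
On the compact pieces $A_u=0$.

Where $s\ge\ell+1$, the metric $e^{-2u}g$ is a constant multiple of
$s^{2\mu}(ds^2+g_0)$. Applying (\ref{change}) with the flat background
$ds^2+g_0$, we get
\begin{align*}
A_u=\mu s^{-2}\big((1+\mu)ds^2-\tfrac12\mu(ds^2+g_0)\big),
\end{align*}
which lies in $\mathcal C$ for small $\mu$.

Thus $g_1=e^{-2u}g$ is complete. Its Schouten tensor $A_1$ lies in
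$\overline{\mathcal C}$ everywhere, and in $\mathcal C$ outside the interior
of some compact set $\mathcal K$. It remains to make the inequality strict.

Choose a function $f$ on $M$ with no critical points in $\mathcal K$. To
obtain one, take a Morse function and move finitely many critical points out
of $\mathcal K$ by a compactly supported diffeomorphism. By Lemma
\ref{convexify}, the $g_1$-Hessian of $e^{qf}$ lies in $\mathcal C$ on
$\mathcal K$ for large $q$. Let $\varphi\in C_c^\infty(M)$ agree with $e^{qf}$
near $\mathcal K$. The Schouten tensor of $e^{-2\delta\varphi}g_1$ is
\begin{align*}
A_1+\delta\big(\nabla^2\varphi+O(\delta)\big).
\end{align*}
For small $\delta>0$ this lies in $\mathcal C$ on $\mathcal K$, because
$\overline{\mathcal C}+\mathcal C\subset\mathcal C$. On the rest of the
support of $\varphi$ it lies in $\mathcal C$ by compactness, and elsewhere it
equals $A_1$. So $e^{-2\delta\varphi}g_1$ has all the properties claimed in
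Theorem \ref{Sharp}. \qed

\section{Appendix}

We prove Proposition \ref{block}. The construction is that of \cite{Myers} and
\cite{KN}, and the discussion of smoothness follows Geroch-Hartle \cite{GH}.
We use Weyl's classical criterion: the metric (\ref{weyl}) is Ricci-flat if
$U$ is an axisymmetric harmonic function on $\mathbf R^3$, in cylindrical
coordinates, and
\begin{align}\label{dk}
dk=r(U_r^2-U_z^2)\,dr+2rU_rU_z\,dz.
\end{align}
The form on the right is closed when $U$ is harmonic. In terms of $q=r^2$, it
equals $\frac12(4qU_q^2-U_z^2)\,dq+4qU_qU_z\,dz$.

\subsection{The potentials}
With $K_0$ the modified Bessel function, let
\begin{align*}
\Gamma(r,z)=2\log r-4\sum_{j\ge1}K_0(2\pi jr)\cos2\pi jz.
\end{align*}
This is the periodic Newtonian potential of unit masses at the points $r=0$,
$z\in\mathbf Z$. It extends harmonically to the complement of these points,
and $\Gamma+(r^2+z^2)^{-1/2}$ is smooth near the origin. Put
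\begin{align*}
U(r,z)=\frac12\int_{-a/2}^{a/2}\Gamma(r,z-z')\,dz'.
\end{align*}
It is harmonic away from the {\it rods}, which are the segments
$[-\frac a2,\frac a2]+\mathbf Z$ of the axis. Define $k$ by (\ref{dk}) and
$k(0,\frac12)=0$.

Like $U$, the function $k$ is even about $z=0$ and about $z=\frac12$, so it
has period $1$. Near the parts of the axis between the rods, $k$ is smooth in
$(q,z)$ and vanishes at $q=0$. Hence (\ref{weyl}) extends smoothly there, with
the $\theta$-circle shrinking to a point.

The exponential decay of $K_0$ gives $(iii)$ for $U$, and then (\ref{dk})
gives it for $k$, with
\begin{align*}
k_a=\lim_{r_1\to\infty}\Big(\int_0^{r_1}rU_r(r,\tfrac12)^2\,dr
-a^2\log r_1\Big).
\end{align*}
Since $U(\cdot,\frac12)/a$ is an average of functions $\Gamma(\cdot,z)$ with
$z$ near $\frac12$, the constant $k_a$ is continuous in $a$ and is $O(a^2)$.

\subsection{Smoothness along the rods}
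Near the rod through the origin, introduce coordinates $x\ge1$, $|y|\le1$ by
\begin{align*}
q=\tfrac14a^2(x^2-1)(1-y^2),\qquad z=\tfrac12axy.
\end{align*}
The potentials of this rod alone are
\begin{align*}
U_0=\tfrac12\log\frac{x-1}{x+1},\qquad
k_0=\tfrac12\log\frac{x^2-1}{x^2-y^2}.
\end{align*}
With a variable $\tau'$ of period $4\pi a$ in place of $\tau$, they define the
Riemannian Schwarzschild metric $h_0$ on $\mathbf R^2\times S^2$. Here $x-1$
is the squared radius on $\mathbf R^2$, and $y$ is the height function on
$S^2$.

The difference $W=U-U_0$ is smooth in $(q,z)$ near the rod, even in $z$, and
$O(a)$. By (\ref{dk}), the function $\hat k=k-k_0$ satisfies
\begin{align*}
d\hat k=a^2(1-y^2)W_q\,dx+aW_z\,dy
+\tfrac12(4qW_q^2-W_z^2)\,dq+4qW_qW_z\,dz.
\end{align*}
So $\hat k$ is smooth in $(x,y)$ up to the boundary. It vanishes for $y=\pm1$,
since $k$ and $k_0$ vanish on the axis between the rods. Along $x=1$ we have
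$d\hat k=2\,dW$. Hence $\hat k=2W-2W_0$ there, where $W_0$ is the common value
of $W$ at the two ends of the rod.

Now set $\tau=e^{-2W_0}\tau'$. Then $h_a-e^{2\hat k-2W}h_0$ equals
\begin{align*}
\big(e^{2W-4W_0}-e^{2\hat k-2W}\big)\frac{x-1}{x+1}\,d\tau'^2
+\tfrac14a^2e^{-2W}\big(1-e^{2\hat k}\big)(x+1)^2(1-y^2)\,d\theta^2.
\end{align*}
The first bracket vanishes at $x=1$, and $1-e^{2\hat k}$ vanishes at $y=\pm1$.
So this tensor is a combination, with smooth coefficients, of the squares of
the smooth forms $(x-1)\,d\tau'$ and $(1-y^2)\,d\theta$. Therefore $h_a$
extends to a smooth metric near $\{0\}\times S^2$, where the $\tau$-circle
shrinks to a point. The period of $\tau$ is $P_a=4\pi ae^{-2W_0}$, which is
continuous in $a$.

By periodicity the same holds at every rod. The resulting manifold $X_a$ has
properties $(i)$--$(iv)$. \qed

\end{document}
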